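\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumerate}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mI}{\mathcal{I}}
\newcommand{\mN}{\mathcal{N}}
\newcommand{\mK}{\mathcal{K}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
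\newcommand{\E}[2]{\mathbb{E}\left[ #1 \mid #2 \right]}
\newcommand{\ip}[2]{\left\langle #1, #2 \right\rangle}
\DeclareMathOperator*{\UClim}{UC\text{-}lim}

\title{Khintchine-type double recurrence in amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Roth theorem and a Khintchine-type theorem for the progressions $\{x, gx, g^2x\}$ in noncommutative groups. Let $\Gamma$ be a finitely generated amenable group. In every measure-preserving $\Gamma$-system, and for every set $A$ of positive measure, the averages of
\[
\mu\left(A \cap T_g^{-1}A \cap T_{g^2}^{-1}A\right)
\]
along two-sided F{\o}lner sequences converge to a positive limit. The optimal bound $\mu(A)^3-\eps$ holds on a two-sided syndetic set of $g$, in all ergodic systems, if and only if every nilpotent quotient of every finite index subgroup of $\Gamma$ is virtually abelian. For the remaining groups, no bound of the form $\mu(A)^\ell$ holds. The positive results extend to pairs of endomorphisms with finite index images, and convergence holds in all countable amenable groups.

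The main step shows that these averages are controlled by the factors on which a finite index subgroup acts as a $2$-step nilpotent group.
\end{abstract}

\maketitle

\section{Introduction}

Ackelsberg, Bergelson, Best, and Shalom have developed a theory of double recurrence with large intersections for actions of abelian groups \cite{abb, abs, ack}. We determine how much of it survives when the group is no longer commutative.

\subsection{Background and motivation}

Khintchine \cite{kh} showed that $\mu(A\cap T^{-n}A)>\mu(A)^2-\eps$ for a set of $n$ with bounded gaps. Furstenberg's ergodic version of Roth's theorem \cite{furstenberg} says that $\mu(A\cap T^{-n}A\cap T^{-2n}A)$ is positive on average when $\mu(A)>0$. The two statements have a common sharpening.

\begin{thm}[Bergelson--Host--Kra \cite{bhk}] \label{thm: bhk}
If $T$ is invertible and ergodic, $A$ is measurable, and $\eps>0$, then the integers $n$ with $\mu(A\cap T^{-n}A\cap T^{-2n}A)>\mu(A)^3-\eps$ form a set with bounded gaps.
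\end{thm}

In a countable abelian group, one may replace $n$ and $2n$ by $\varphi(g)$ and $\psi(g)$ for suitable endomorphisms $\varphi,\psi$. This was proved in \cite{abb} when all three of $\varphi$, $\psi$, $\psi-\varphi$ have finite index image, in \cite{abs} when two of them do, and in \cite{ack} when one does, under an additional hypothesis such as injectivity. For recent polynomial variants, see \cite{bz, hs}.

For general amenable groups, the known Roth theorems concern a different configuration. Bergelson, McCutcheon, and Zhang \cite{bmz} treat $\mu(A\cap T_g^{-1}A\cap (T_gS_g)^{-1}A)$ for two \emph{commuting} actions $T$ and $S$. Their work was extended in \cite{bm, austin}, and Chu and Zorin-Kranich \cite{czk} obtained the bound $\mu(A)^4-\eps$ for ergodic systems. One cannot take $S=T$ in these results unless the transformations $T_g$ commute, so they do not produce the progressions $\{x,gx,g^2x\}$.

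The obstacle is that $g\mapsto g^2$ is not a homomorphism. In a nilpotent group it is a polynomial map, and recurrence and convergence theorems are available \cite{leibman, zk-ip, zk}. In other groups, repeated van der Corput differencing need not terminate. Moreover, Bergelson and Leibman \cite{bl-failure} showed that the Roth theorem for $T^n, S^n$ can fail when $T$ and $S$ generate a solvable group of exponential growth. At the other extreme, progressions of length three are known to mix in finite quasirandom groups, by work of Tao \cite{tao}, Peluse \cite{peluse}, and finally Bhangale, Harsha, and Roy \cite{bhr}. To our knowledge, both parts of the next question have been open outside the (virtually) nilpotent and abelian settings just described.

\begin{quest} \label{quest: main}
Let $\Gamma$ be an amenable group. Is $\mu(A\cap T_g^{-1}A\cap T_{g^2}^{-1}A)$ positive on average when $\mu(A)>0$? For which $\Gamma$ does Theorem \ref{thm: bhk} hold?
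\end{quest}

We answer both parts for all finitely generated amenable groups.

\subsection{Main results}

A \emph{$\Gamma$-system} $(X,\mX,\mu,(T_g)_{g\in\Gamma})$ is a standard probability space with measure-preserving maps satisfying $T_e=\id$ and $T_{gh}=T_gT_h$. Our notions of averaging and largeness are two-sided. For abelian groups they are the usual ones.

\begin{defn}
Let $\Gamma$ be a countable amenable group. A mean on $\Gamma$ is \emph{invariant} if it is invariant under both left and right translations. For a bounded function $u$ on $\Gamma$, we write $\UClim_{g\in\Gamma}u(g)=L$ if every invariant mean assigns the value $L$ to $u$. The averages of $u$ along every two-sided F{\o}lner sequence then converge to $L$. A set $S\subseteq\Gamma$ is \emph{syndetic} if $FSF=\Gamma$ for some finite set $F$.
\end{defn}

Call $(\varphi,\psi)$ a \emph{finite index pair} if $\varphi,\psi\in\End(\Gamma)$ both have finite index image. Given such a pair and $A\in\mX$, put
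\[
c_A(g)=\mu\left(A\cap T_{\varphi(g)}^{-1}A\cap T_{\psi(g)}A\right).
\]
The main case is $\varphi=\psi=\id$, where $c_A(g)=\mu(A\cap T_g^{-1}A\cap T_{g^2}^{-1}A)$. We say that $(\varphi,\psi)$ has the \emph{large intersections property} if $\{g : c_A(g)>\mu(A)^3-\eps\}$ is syndetic for every ergodic $\Gamma$-system, every $A\in\mX$, and every $\eps>0$.

\begin{thm} \label{thm: roth}
Let $\Gamma$ be a finitely generated amenable group and $(\varphi,\psi)$ a finite index pair. In any $\Gamma$-system, if $\mu(A)>0$, then $\UClim_{g\in\Gamma}c_A(g)$ exists and is positive. In particular, $\{g: c_A(g)>\delta\}$ is syndetic for some $\delta>0$.
\end{thm}

\begin{thm} \label{thm: main}
For a finitely generated amenable group $\Gamma$, the following are equivalent:
\begin{enumerate}[(i)]
\item every finite index pair has the large intersections property;
\item the pair $(\id,\id)$ has the large intersections property;
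\item there is $\ell\in\N$ such that, for every ergodic $\Gamma$-system and every $A\in\mX$, the set
\[
\left\{g\in\Gamma:\mu\left(A\cap T_g^{-1}A\cap T_{g^2}^{-1}A\right)\ge\mu(A)^\ell\right\}
\]
is syndetic;
\item every nilpotent quotient of every finite index subgroup of $\Gamma$ is virtually abelian.
\end{enumerate}
\end{thm}

Condition (iv) holds whenever the abelianizations of all finite index subgroups have rank at most one. Thus Theorem \ref{thm: bhk} is true in the lamplighter group $(\Z/2\Z)\wr\Z$, in the Baumslag--Solitar groups $BS(1,n)$, in $\Z^2\rtimes_M\Z$ for hyperbolic $M$, and in the Grigorchuk group. It is false in the discrete Heisenberg group and in $\Z\wr\Z$. Exponential growth, which destroys recurrence in \cite{bl-failure}, is therefore not the obstruction here.

Both theorems come from a description of a characteristic factor. Write $U_gf=f\circ T_g^{-1}$, so that $U$ is a unitary representation, and let
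\[
I_g(f_0,f_1,f_2)=\int_X f_0\cdot U_{\varphi(g)}^{-1}f_1\cdot U_{\psi(g)}f_2\,d\mu .
\]
Then $c_A(g)=I_g(\ind_A,\ind_A,\ind_A)$. For a subgroup $\Lambda$, let $\mI(\Lambda)$ be the $\sigma$-algebra of $\Lambda$-invariant sets, and let $\gamma_3(\Lambda)=[\Lambda,[\Lambda,\Lambda]]$. Define
\[
\mN=\bigvee_{[\Gamma:\Lambda]<\infty}\mI(\gamma_3(\Lambda)).
\]
A \emph{character} of $\Gamma$ will always mean a homomorphism $\Gamma\to S^1$.

\begin{thm} \label{thm: structure}
Let $\Gamma$ be a countable amenable group, $(\varphi,\psi)$ a finite index pair, and $\chi$ a character of $\Gamma$. In any $\Gamma$-system and for any $f_0,f_1,f_2\in L^\infty(\mu)$:
\begin{enumerate}[(1)]
\item the limit $\UClim_{g\in\Gamma}\chi(g)I_g(f_0,f_1,f_2)$ exists;
\item if $\Gamma$ is finitely generated, the limit is unchanged when each $f_i$ is replaced by $\E{f_i}{\mN}$.
\end{enumerate}
\end{thm}

For example, if $\Gamma$ is one of the infinite finitely generated simple amenable groups of Juschenko and Monod \cite{jm}, then $\mN=\mI(\Gamma)$. In that case $\UClim_g c_A(g)=\mu(A)^3$ in every ergodic system.

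\subsection{Combinatorial consequences and questions}

Let $d^*$ denote upper Banach density with respect to left F{\o}lner sequences. For $E\subseteq\Gamma$, the ergodic correspondence principle \cite[Theorem 2.8]{bf} provides an ergodic system and a set $A$ with $\mu(A)=d^*(E)$ and $d^*(\bigcap_i g_i^{-1}E)\ge\mu(\bigcap_i T_{g_i}^{-1}A)$ for all finite families $(g_i)$. This gives:

\begin{cor}
Let $\Gamma$ be a finitely generated amenable group, and let $E\subseteq\Gamma$ with $d^*(E)>0$. There is $\delta>0$ such that
\[
d^*\left(\{x\in\Gamma : x,\,gx,\,g^2x\in E\}\right)>\delta
\]
for a syndetic set of $g$. If $\Gamma$ satisfies condition (iv) of Theorem \ref{thm: main}, then $\delta$ may be any number less than $d^*(E)^3$.
\end{cor}

\begin{rem}
Removing finite generation from Theorem \ref{thm: roth} would settle a question of Gowers on graph codes; see \cite{alon}. The question is whether a family of graphs on $n$ vertices must have density $o(1)$ if no symmetric difference of two members is a clique. We indicate the connection, which is not used below. Let $V=\bigoplus_i\F_2$ and $H=\bigoplus_{i<j}\F_2$, and give $\Gamma=V\times H$ the product
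\[
(v,h)(v',h')=\left(v+v',\,h+h'+(v_iv_j')_{i<j}\right).
\]
The square of $(v,h)$ is the complete graph on the support of $v$. Families of density bounded away from zero would give, in the limit, an $H$-system with a set of positive measure that is disjoint from its translates by cliques. Co-inducing to $\Gamma$ gives a set $A$ of positive measure with $\mu(A\cap T_{g^2}^{-1}A)=0$ for every $g=(v,h)$ such that $v$ has at least two nonzero coordinates.
\end{rem}

Our proofs use invariance on both sides, and they establish weak convergence only.

\begin{quest}
Do Theorems \ref{thm: roth} and \ref{thm: main} hold with one-sided syndeticity? Do the averages of $U_g^{-1}f_1\cdot U_gf_2$ converge in norm?
\end{quest}

\subsection{Outline of the paper}

Section \ref{sec: prelim} collects standard facts. The core of the proof occupies Sections \ref{sec: squares} and \ref{sec: factor}. There we differ from the usual van der Corput scheme by sending the increment to infinity \emph{first}. Conjugation of the increment then becomes a unitary representation $C$, and the problem reduces to averages of $R_{g^2}C_g$ for two commuting representations. Section \ref{sec: squares} shows that these averages converge and detect only virtually abelian behavior. The Cauchy--Schwarz steps that bring in conjugacy classes are modeled on those of Bhangale, Harsha, and Roy \cite{bhr}. In Section \ref{sec: factor} we translate this back to the original system and prove Theorem \ref{thm: structure}. Theorem \ref{thm: roth} is proved in Section \ref{sec: roth}, and Theorem \ref{thm: main} in Section \ref{sec: khintchine}.

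\section{Preliminaries} \label{sec: prelim}

In this section $\Gamma$ is a countable amenable group. All F{\o}lner sequences are two-sided.

\subsection{Uniform Ces\`aro limits and invariant means}

We write $m(u)$ or $m_g[u(g)]$ for the value of a mean $m$ at $u$. Means of bounded Hilbert space-valued or operator-valued functions are taken in the weak sense. In an iterated expression $m_ym_g[\,\cdot\,]$, the mean in $g$ is taken first, and the order matters.

If $m$ is invariant and $\Lambda$ has finite index, then each coset of $\Lambda$ has mass $1/[\Gamma:\Lambda]$, and the normalized restriction of $m$ to $\Lambda$ is an invariant mean on $\Lambda$. Invariant means push forward to invariant means under inversion and under surjective homomorphisms.

\begin{lem} \label{lem: means}
\leavevmode
\begin{enumerate}[(1)]
\item A set $S$ is syndetic if and only if $m(\ind_S)>0$ for every invariant mean $m$.
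\item Suppose $u(g)=\int u_z(g)\,d\sigma(z)$, where $z\mapsto\sup_g|u_z(g)|$ is integrable. If $\UClim_g u_z(g)=L_z$ for almost every $z$, then $\UClim_g u(g)=\int L_z\,d\sigma(z)$.
\item If a mean $m_1$ is invariant under left and right translations by a subgroup $\Lambda$ of finite index $n$, then $m_1\le n^2m_2$ for some invariant mean $m_2$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix a F{\o}lner sequence $(F_k)$ and put $A_ku(g)=|F_k|^{-2}\sum_{a,b\in F_k}u(agb)$. For any sequence $(g_k)$, every weak$^*$ limit point of the functionals $u\mapsto A_ku(g_k)$ is an invariant mean.

(1) If $FSF=\Gamma$, then $m(\ind_S)\ge|F|^{-2}$. If $S$ is not syndetic, choose $g_k\notin F_k^{-1}SF_k^{-1}$. Then $A_k\ind_S(g_k)=0$, so some invariant mean vanishes on $S$.

(2) The opening observation, together with $m(A_ku)=m(u)$, shows that $\UClim_g u(g)=L$ if and only if $\sup_g|A_ku(g)-L|\to0$. Now apply dominated convergence.

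(3) Take $m_2(u)=n^{-2}\sum_{s,t}(m_1)_g[u(sgt)]$, where $s$ and $t$ run over representatives of the cosets $s\Lambda$ and $\Lambda t$, both including $e$.
\end{proof}

Let $H$ be a Hilbert space and $m$ an invariant mean. We denote by $L^2(m;H)$ the Hilbert space obtained from the bounded functions $\Gamma\to H$, with the form $\ip{u}{u'}=m_a\ip{u(a)}{u'(a)}$, by factoring out null vectors and completing. Since $m$ is invariant under conjugation,
\begin{equation} \label{eq: conj}
(C_gu)(a)=u(g^{-1}ag)
\end{equation}
defines a unitary representation of $\Gamma$ on $L^2(m;H)$. We call it the \emph{conjugation representation}.

\subsection{Unitary representations}

Let $\pi$ be a unitary representation of $\Gamma$ on $H$, and let $m$ be an invariant mean. For an irreducible finite-dimensional representation $\sigma$, write $H_\sigma$ for the $\sigma$-isotypic subspace. We use the following classical facts; see \cite{br} for (R2) and (R3).
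\begin{enumerate}[(R1)]
\item The operator $m_g[\pi(g)]$ is the orthogonal projection onto the fixed vectors, and F{\o}lner averages of $\pi$ converge to it strongly.
\item If $v$ is orthogonal to all finite-dimensional invariant subspaces, then $m_g|\ip{\pi(g)v}{w}|=0$ for every $w$.
\item The fixed vectors of $\pi\otimes\pi$ lie in $\bigoplus_\sigma H_{\bar\sigma}\otimes H_\sigma$.
\end{enumerate}

We call $\pi$ a \emph{factor representation} if the center of the von Neumann algebra $\pi(\Gamma)''$ consists of scalars. If $H$ is separable, then $\pi$ has a \emph{central decomposition} as a direct integral of factor representations, and every operator commuting with $\pi$ is decomposable with respect to it \cite[\S8.4]{dixmier}.

\begin{lem} \label{lem: tits}
A finite-dimensional unitary representation of $\Gamma$ is trivial on $[\Lambda,\Lambda]$ for some normal subgroup $\Lambda$ of finite index.
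\end{lem}

\begin{proof}
The image contains no nonabelian free group, so it is virtually solvable by the Tits alternative \cite{tits}. The identity component of its closure is a connected solvable compact Lie group, and hence is abelian. Let $\Lambda$ be the preimage of this component.
\end{proof}

\subsection{Finite index subgroups}

Suppose $\Gamma$ is finitely generated. It has finitely many subgroups of each finite index, so the intersection $\Gamma_k$ of all subgroups of index at most $k$ is a normal subgroup of finite index. Every endomorphism of $\Gamma$ maps $\Gamma_k$ into itself. Thus a finite index pair restricts to a finite index pair on $\Gamma_k$, and it induces one on $\Gamma_k/\gamma_3(\Gamma_k)$.

In a $\Gamma$-system, the $\sigma$-algebras
\[
\mN_k=\mI(\gamma_3(\Gamma_k))
\]
are $\Gamma$-invariant and increase to $\mN$. The factor $\mN$ does not change if $\Gamma$ is replaced by a subgroup of finite index.

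\section{Averages along squares} \label{sec: squares}

Throughout this section, $\Gamma$ is a countable amenable group, $(\varphi,\psi)$ is a finite index pair, and $R$ and $C$ are any two commuting unitary representations of $\Gamma$ on a Hilbert space $\Hil$. Put
\[
\pi_y=R_{\varphi(y)\psi(y)}C_y .
\]
This is not a representation in general. Instead it satisfies
\begin{equation} \label{eq: increment}
\pi_y^{-1}\pi_{yg}=R_{\psi(y)^{-1}\varphi(g)\psi(y)}\,R_{\psi(g)}\,C_g .
\end{equation}
For a normal subgroup $\Lambda$ of finite index, let $\Hil^\Lambda$ be the space of vectors fixed by both $R_{\psi(n)}$ and $C_n$ for every $n\in[\Lambda,\Lambda]$.

\begin{prop} \label{prop: squares}
For all $v,w\in\Hil$, the limit $\UClim_{y\in\Gamma}\ip{\pi_yv}{w}$ exists. If $\Gamma$ is finitely generated and $v\perp\Hil^\Lambda$ for every $\Lambda$, then the limit is zero.
\end{prop}

We first treat two extreme cases.

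\begin{lem} \label{lem: wm}
Suppose $R$ is a factor representation with no nonzero finite-dimensional subrepresentation. Then $m_y[\pi_yv]=0$ for every $v\in\Hil$ and every invariant mean $m$.
\end{lem}

\begin{proof}
Let $V=m_y[\pi_yv]$. By left invariance and \eqref{eq: increment},
\begin{equation} \label{eq: V}
\|V\|^2=m_ym_g\ip{\pi_{yg}v}{\pi_yv}
=m_ym_g\ip{R_{\psi(g)}C_gv}{R_{\psi(y)^{-1}\varphi(g)^{-1}\psi(y)}v}.
\end{equation}
The mean $\varphi_*m$ is invariant on both sides under $\varphi(\Gamma)$. By Lemma \ref{lem: means}(3), it is bounded by a constant multiple of an invariant mean $m'$. It follows that
\[
\mathcal{L}(\zeta)=m_g\ip{R_{\psi(g)}C_gv}{\zeta(\varphi(g))}
\]
defines a bounded conjugate-linear functional on $L^2(m';\Hil)$. Let $D$ be the conjugation representation on this space, and let $\xi(h)=R_h^{-1}v$. Then \eqref{eq: V} reads
\[
\|V\|^2=m_y\left[\mathcal{L}(D_{\psi(y)}\xi)\right]=\mathcal{L}(P\xi),
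\]
where, by (R1), $P$ is the projection onto the vectors fixed by $D\circ\psi$. It remains to show that $P\xi=0$.

For $s\in\Gamma$, we have
\[
\ip{D_s\xi}{\xi}=m'_h\ip{R_{s^{-1}h^{-1}s}v}{R_{h^{-1}}v}=\ip{M_sR_sv}{v},
\qquad\text{where } M_s=m'_h\left[R_{hs^{-1}h^{-1}}\right].
\]
The contraction $M_s$ belongs to $R(\Gamma)''$. It commutes with $R$ because $m'$ is left invariant. Since $R$ is a factor representation, $M_s$ is a scalar, and therefore
\[
\|P\xi\|^2=m_y\ip{D_{\psi(y)}\xi}{\xi}\le m_y\left|\ip{R_{\psi(y)}v}{v}\right|.
\]
A finite-dimensional subspace invariant under the finite index subgroup $\psi(\Gamma)$ generates a finite-dimensional $\Gamma$-invariant subspace. So $R\circ\psi$ has no nonzero finite-dimensional subrepresentation, and the last mean is zero by (R2).
\end{proof}

\begin{lem} \label{lem: va}
Suppose $R$ is trivial on $[\Lambda_0,\Lambda_0]$, where $\Lambda_0$ is a normal subgroup of finite index. Let $\Lambda=\varphi^{-1}(\Lambda_0)\cap\psi^{-1}(\Lambda_0)$. Then $m_y[\pi_yv]$ is the same for all invariant means $m$, and it vanishes if $v\perp\Hil^\Lambda$.
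\end{lem}

\begin{proof}
Fix $y_0\in\Gamma$, and set $\tau(h)=\pi_{y_0}^{-1}\pi_{y_0h}$ for $h\in\Lambda$. The group $R(\Lambda_0)$ is abelian and commutes with $C$, so \eqref{eq: increment} shows that $\tau$ is a unitary representation of $\Lambda$. Let $P_{y_0}$ be the projection onto its fixed vectors. By (R1),
\[
m_y[\pi_yv]=\frac{1}{[\Gamma:\Lambda]}\sum_{y_0}\pi_{y_0}P_{y_0}v,
\]
where $y_0$ runs over coset representatives for $\Lambda$. This does not depend on $m$. For $n\in[\Lambda,\Lambda]$, we have $R_{\psi(n)}=\id$ and $\tau(n)=C_n$. Hence the range of each $P_{y_0}$ lies in $\Hil^\Lambda$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop: squares}]
Passing to the subspace generated by $v$ and $w$ under $R$ and $C$, we may assume that $\Hil$ is separable. Take the central decomposition of $R$, say
\[
\Hil=\int^\oplus\Hil_z\,d\sigma(z),\qquad R=\int^\oplus R^{(z)}\,d\sigma(z),\qquad C=\int^\oplus C^{(z)}\,d\sigma(z).
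\]
For almost every $z$, the representations $R^{(z)}$ and $C^{(z)}$ commute and $R^{(z)}$ is a factor representation.

If $R^{(z)}$ has no nonzero finite-dimensional subrepresentation, then Lemma \ref{lem: wm} applies. Otherwise, by Lemma \ref{lem: tits}, there is a normal finite index subgroup $\Lambda_0$ such that $R^{(z)}([\Lambda_0,\Lambda_0])$ has nonzero fixed vectors. The projection onto them lies in the center of $R^{(z)}(\Gamma)''$, so it is the identity, and Lemma \ref{lem: va} applies. In both cases the limit exists on the fiber. By Lemma \ref{lem: means}(2), it exists on $\Hil$.

The projection onto $\Hil^\Lambda$ is a strong limit of F{\o}lner averages, so it is the direct integral of the projections onto the spaces $\Hil_z^\Lambda$. If $\Gamma$ is finitely generated, there are only countably many $\Lambda$. The hypothesis on $v$ then implies that, for almost every $z$, we have $v_z\perp\Hil_z^\Lambda$ for all $\Lambda$. By the two lemmas, almost all of the limits on the fibers vanish.
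\end{proof}

\section{Convergence and the characteristic factor} \label{sec: factor}

\subsection{Reduction to two commuting representations}

Fix a $\Gamma$-system, a finite index pair $(\varphi,\psi)$, a character $\chi$, and $f_1,f_2\in L^\infty(\mu)$. For an invariant mean $m$, let
\[
W_m=m_y[u_y]\in L^2(\mu),\qquad\text{where } u_y=\chi(y)\,U_{\varphi(y)}^{-1}f_1\cdot U_{\psi(y)}f_2 .
\]
On $L^2(m;L^2(\mu))$ we have the conjugation representation $C$ from \eqref{eq: conj} and the representation $(R_gu)(a)=U_g(u(a))$. These commute. Define vectors $v$ and $w$ in this space by
\begin{equation} \label{eq: v}
v(a)=\bar f_2\cdot U_{\psi(a)}f_2,\qquad w(a)=\overline{\chi(a)}\,f_1\cdot U_{\varphi(a)}^{-1}\bar f_1 .
\end{equation}

\begin{lem} \label{lem: identity}
For any invariant means $m$ and $m'$,
\[
\ip{W_m}{W_{m'}}=m'_y\ip{R_{\varphi(y)\psi(y)}C_yv}{w}_{L^2(m;L^2(\mu))}.
\]
\end{lem}

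\begin{proof}
Right invariance of $m$ gives $\ip{W_m}{W_{m'}}=m'_ym_a\ip{u_{ay}}{u_y}$. Applying $U_{\varphi(y)}$ to the integrand,
\begin{align*}
\ip{u_{ay}}{u_y}
&=\chi(a)\int_X \bar f_1\cdot U_{\varphi(a)}^{-1}f_1\cdot U_{\varphi(y)\psi(y)}\bar f_2\cdot U_{\varphi(y)\psi(ay)}f_2\,d\mu\\
&=\int_X\overline{w(a)}\cdot U_{\varphi(y)\psi(y)}\left(v(y^{-1}ay)\right)d\mu . \qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: structure}(1)]
By Proposition \ref{prop: squares}, the right hand side in Lemma \ref{lem: identity} does not depend on $m'$. Hence $\ip{W_m}{W_{m'}}=\|W_m\|^2$. Exchanging the two means gives $\ip{W_{m'}}{W_m}=\|W_{m'}\|^2$, and so $\|W_m-W_{m'}\|^2=0$. Finally, $m_g[\chi(g)I_g(f_0,f_1,f_2)]=\int f_0W_m\,d\mu$.
\end{proof}

\subsection{Representations of a commutator subgroup}

In this subsection the system is ergodic. We fix an invariant mean $m$ and a normal subgroup $\Lambda$ of finite index, and we put $N=[\Lambda,\Lambda]$. For a homomorphism $\sigma:N\to U(d)$ and $g\in\Gamma$, define $\sigma^g(n)=\sigma(g^{-1}ng)$. This gives an action of $\Gamma$ on the equivalence classes of irreducible finite-dimensional representations of $N$. Let $H_\sigma$ be the $\sigma$-isotypic subspace of $L^2(\mu)$ for the action of $N$.

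For $\phi,\phi'\in L^\infty(\mu)$, define $J(\phi\otimes\phi')\in L^2(m;L^2(\mu))$ by
\[
J(\phi\otimes\phi')(a)=\phi\cdot U_a\phi'.
\]
By ergodicity and (R1),
\[
\ip{J(\phi\otimes\phi')}{J(\theta\otimes\theta')}=m_a\int_X\phi\,\bar\theta\cdot U_a\left(\phi'\,\bar\theta'\right)d\mu=\ip{\phi}{\theta}\ip{\phi'}{\theta'}.
\]
So $J$ extends to an isometry on $L^2(\mu)\otimes L^2(\mu)$. Directly from the definitions,
\begin{equation} \label{eq: intertwine}
R_gC_gJ=J(U_g\otimes U_g).
\end{equation}

The next two lemmas separate the classes with finite and infinite orbit.

\begin{lem} \label{lem: finite orbit}
If the class of $\sigma$ has finite orbit, then all functions in $H_\sigma$ are $\mN$-measurable.
\end{lem}

\begin{proof}
The stabilizer $\Lambda_1$ of the class of $\sigma$ in $\Lambda$ has finite index. For $g\in\Lambda_1$, there is a unitary matrix $V_g$, unique up to a scalar, with $\sigma(gng^{-1})=V_g\sigma(n)V_g^{-1}$ for all $n\in N$. Conjugation by $V_g$ is a finite-dimensional unitary representation of $\Lambda_1$ on the space of $d\times d$ matrices. By Lemma \ref{lem: tits}, it is trivial on $[\Lambda_2,\Lambda_2]$ for some finite index subgroup $\Lambda_2\le\Lambda_1$.

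Let $n\in[\Lambda_2,\Lambda_2]\le N$. Since we can take $V_n=\sigma(n)$, the matrix $\sigma(n)$ is scalar. Hence $\sigma(gng^{-1})=\sigma(n)$ for every $g\in\Lambda_2$. This shows that $\gamma_3(\Lambda_2)\le\ker\sigma$, so every function in $H_\sigma$ is $\gamma_3(\Lambda_2)$-invariant.
\end{proof}

\begin{lem} \label{lem: infinite orbit}
If the class of $\sigma$ has infinite orbit, then $J(H_{\bar\sigma}\otimes H_\sigma)$ is orthogonal to every vector fixed by $R(N)$.
\end{lem}

\begin{proof}
The space $H_\sigma$ is the closed span of the entries of row vectors $\phi=(\phi_1,\dots,\phi_d)$ of functions satisfying $U_n\phi=\phi\,\sigma(n)$ for $n\in N$. The pointwise norm $|\phi|$ is $N$-invariant, so by truncation it is enough to consider bounded $\phi$. Let $\phi,\phi'$ be two such vectors with $|\phi|,|\phi'|\le1$. We must prove the claim for each $J(\bar\phi_i\otimes\phi'_j)$.

These functions are the entries of the matrix $\Psi(a)=\phi^*\,U_a\phi'$, which has Hilbert--Schmidt norm at most $1$ at almost every point. For $n\in N$,
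\begin{equation} \label{eq: Psi}
U_n\Psi(a)=\sigma(n)^{-1}\,\Psi(a)\,\sigma^a(n).
\end{equation}

Let $(F_k)$ be a F{\o}lner sequence in $N$, and let $\Sigma=\Hom(N,U(d))$, a compact metrizable space under pointwise convergence. For $\tau\in\Sigma$, let $\beta_k(\tau)\in[0,1]$ be the norm of the operator
\[
M\mapsto\frac{1}{|F_k|}\sum_{n\in F_k}\sigma(n)^{-1}M\,\tau(n)
\]
on $d\times d$ matrices with the Hilbert--Schmidt norm. Each $\beta_k$ is continuous. By (R1) and Schur's lemma, $\beta_k(\tau)\to0$ unless $\tau$ is equivalent to $\sigma$.

The functional $f\mapsto m_a[f(\sigma^a)]$ on $C(\Sigma)$ is given by a Borel probability measure $\nu$. Since $(\sigma^a)^g=\sigma^{ga}$, this measure is $\Gamma$-invariant. The equivalence class of $\sigma$ is a compact subset of $\Sigma$ with infinitely many disjoint translates, so it is $\nu$-null. By \eqref{eq: Psi} and dominated convergence,
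\[
\Big\|\frac{1}{|F_k|}\sum_{n\in F_k}R_nJ(\bar\phi_i\otimes\phi'_j)\Big\|^2\le m_a\left[\beta_k(\sigma^a)^2\right]=\int_\Sigma\beta_k^2\,d\nu\longrightarrow0 .
\]
The claim follows from (R1).
\end{proof}

\begin{prop} \label{prop: orthogonal}
If $f\in L^\infty(\mu)$ and $\E{f}{\mN}=0$, then the vector $a\mapsto\bar f\cdot U_af$ is orthogonal to every $\xi\in L^2(m;L^2(\mu))$ that is fixed by both $R(N)$ and $C(N)$.
\end{prop}

\begin{proof}
The inner product in question is $\ip{\bar f\otimes f}{J^*\xi}$. By \eqref{eq: intertwine}, $J^*\xi$ is fixed by $U_n\otimes U_n$ for all $n\in N$. By (R3), it lies in $\bigoplus_\sigma H_{\bar\sigma}\otimes H_\sigma$. Its components with infinite orbit vanish by Lemma \ref{lem: infinite orbit}. The other components are orthogonal to $\bar f\otimes f$, because $f\perp H_\sigma$ by Lemma \ref{lem: finite orbit}.
\end{proof}

\subsection{The characteristic factor}

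\begin{proof}[Proof of Theorem \ref{thm: structure}(2)]
We first show that the limit is zero when $\E{f_2}{\mN}=0$. By the mean ergodic theorem for the groups $\gamma_3(\Gamma_k)$, this hypothesis passes to almost every ergodic component. By Lemma \ref{lem: means}(2), we may therefore assume that the system is ergodic.

Then $X$ is a finite union of sets $X_i$ on which $\psi(\Gamma)$ acts ergodically, and each $X_i$ belongs to $\mN$. Regard $X_i$ as an ergodic $\Gamma$-system under $g\mapsto T_{\psi(g)}$. Its own factor $\mN$ is contained in that of $X$, since $\psi(\gamma_3(\Lambda))=\gamma_3(\psi(\Lambda))$ and $\psi(\Lambda)$ has finite index whenever $\Lambda$ does. Thus Proposition \ref{prop: orthogonal} applies to $f_2|_{X_i}$ in this system.

The space $L^2(m;L^2(\mu))$ is the orthogonal sum of the corresponding spaces for the $X_i$, and each summand is invariant under $R\circ\psi$ and $C$. We conclude that the vector $v$ in \eqref{eq: v} is orthogonal to every vector fixed by $R_{\psi(n)}$ and $C_n$ for all $n\in[\Lambda,\Lambda]$, for each normal finite index subgroup $\Lambda$. Proposition \ref{prop: squares} and Lemma \ref{lem: identity} now give $W_m=0$.

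The substitution $g\mapsto g^{-1}$ exchanges the roles of $(f_1,\varphi)$ and $(f_2,\psi)$, so the limit also vanishes when $\E{f_1}{\mN}=0$. We may thus replace $f_1$ and $f_2$ by their conditional expectations. Since $\mN$ is $\Gamma$-invariant, we may then do the same with $f_0$.
\end{proof}

\section{The Roth theorem} \label{sec: roth}

We use the nilpotent Roth theorem \cite{leibman, bl-roth} in the following form: if $S$ and $T$ generate a nilpotent group of measure-preserving transformations and $\mu(B)>0$, then $\mu(B\cap S^{-b}B\cap T^{-b}B)>0$ for some $b\in\N$. When $\varphi=\psi=\id$, we need it only for $S=T^{-1}$, where it is the classical Roth theorem.

\begin{lem} \label{lem: uniform}
For each $\beta>0$, there are $L\in\N$ and $\delta>0$ with the following property. If $S,T$ generate a nilpotent group of step at most $2$ and $\mu(B)\ge\beta$, then
\[
\sum_{b=1}^L\mu\left(B\cap S^{-b}B\cap T^{-b}B\right)\ge\delta .
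\]
\end{lem}

\begin{proof}
The data $(S,T,B)$ determine a shift-invariant probability measure on $\{0,1\}^H$, where $H$ is the free $2$-step nilpotent group on two generators. The relevant intersections correspond to cylinder sets. If the lemma failed, a weak$^*$ limit of such measures would contradict the nilpotent Roth theorem.
\end{proof}

The following is a version of Varnavides's averaging argument \cite{varnavides}.

\begin{prop} \label{prop: nilpotent}
Theorem \ref{thm: roth} holds for a finitely generated nilpotent group $Q$ of step at most $2$.
\end{prop}

\begin{proof}
Let $\mu(B)>0$. By Theorem \ref{thm: structure}(1), the limit $\lambda=\UClim_gc_B(g)$ exists. Applying Lemma \ref{lem: uniform} with $S=T_{\varphi(g)}$ and $T=T_{\psi(g)}^{-1}$, we get
\begin{equation} \label{eq: varnavides}
\sum_{b=1}^Lc_B(g^b)\ge\delta\qquad\text{for every } g\in Q.
\end{equation}

Let $m$ be an invariant mean, and let $m^{(b)}$ be its image under $g\mapsto g^b$. In a $2$-step nilpotent group, the formula $(xy)^b=x^by^b[y,x]^{\binom b2}$ gives
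\[
\left(u^{1+b}\,g\,u^{1-b}\right)^b=u^{2b}g^b\qquad\text{and}\qquad\left(u^{1-b}\,g\,u^{1+b}\right)^b=g^bu^{2b}.
\]
So $m^{(b)}$ is invariant on both sides under the subgroup generated by the $2b$-th powers. This subgroup has finite index $n_b$, because a finitely generated nilpotent group of finite exponent is finite. By Lemma \ref{lem: means}(3), $m^{(b)}(c_B)\le n_b^2\lambda$. Applying $m$ to \eqref{eq: varnavides} yields $\lambda\sum_{b\le L}n_b^2\ge\delta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: roth}]
By Theorem \ref{thm: structure}, the limit exists and equals $\UClim_gI_g(f,f,f)$, where $f=\E{\ind_A}{\mN}$. Choose $\eta>0$ so that $A'=\{f\ge\eta\}$ has positive measure. Then $I_g(f,f,f)\ge\eta^3c_{A'}(g)$.

Since $A'\in\mN$, martingale convergence shows that $B=\{\E{\ind_{A'}}{\mN_k}\ge3/4\}$ has positive measure for some $k$. The $\sigma$-algebra $\mN_k$ is invariant, so a union bound for conditional probabilities gives $c_{A'}(g)\ge c_B(g)/4$.

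On $\mN_k$, the group $\Gamma_k$ acts through $Q=\Gamma_k/\gamma_3(\Gamma_k)$. By Proposition \ref{prop: nilpotent}, the function $c_B$ has a positive limit $\lambda$ on $Q$. Every invariant mean on $\Gamma$ therefore assigns to $c_B$ a value at least $\lambda/[\Gamma:\Gamma_k]$. This proves positivity.

If $\delta$ is less than the limit of $c_A$, then $\{g:c_A(g)>\delta\}$ has positive mass for every invariant mean. By Lemma \ref{lem: means}(1), it is syndetic.
\end{proof}

\section{Khintchine-type recurrence} \label{sec: khintchine}

\subsection{Groups with large intersections}

We average against a weight concentrated on a Bohr set, following a strategy from \cite{fra} that is also used in \cite{abb, abs, ack}.

\begin{prop} \label{prop: positive}
If $\Gamma$ is a finitely generated amenable group satisfying condition (iv) of Theorem \ref{thm: main}, then every finite index pair has the large intersections property.
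\end{prop}

\begin{proof}
Fix an ergodic system, a set $A$, and $\eps>0$. Choose $k$ so that $f=\E{\ind_A}{\mN_k}$ is within $\eps$ of $\E{\ind_A}{\mN}$ in $L^2(\mu)$. By (iv), the group $\Gamma_k/\gamma_3(\Gamma_k)$ is virtually abelian. Hence, for some $j\ge k$, the group $\Lambda=\Gamma_j$ acts on $\mN_k$ by commuting transformations. From now on $m$ is an arbitrary invariant mean on $\Lambda$.

On $L^2(\mN_k)$, the operators $\rho_g=U_{\varphi(g)}U_{\psi(g)}$ form a representation of $\Lambda$. Its eigenfunctions span $L^2(\mK_1)$ for a $\Lambda$-invariant $\sigma$-algebra $\mK_1\subseteq\mN_k$. In the same way, the eigenfunctions of $g\mapsto U_{\varphi(g)}$ in $L^2(\mN_k)$ span $L^2(\mK_2)$ for some $\mK_2\subseteq\mN_k$. Put $F=\E{f}{\mK_1}$ and $G=\E{F}{\mK_2}$.

\medskip
\noindent\underline{Claim}: $m_g[\chi(g)I_g(f,f,f)]=m_g[\chi(g)I_g(F,F,F)]$ for every character $\chi$ of $\Lambda$.
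\medskip

Apply Lemma \ref{lem: identity} to the $\Lambda$-system $\mN_k$, with $\E{f_2}{\mK_1}=0$. Here $C_yv=v$ by commutativity, and $y\mapsto R_{\varphi(y)\psi(y)}$ is a representation. If $P$ is the projection onto its fixed vectors, then $\|W_m\|^2=\ip{Pv}{w}$. Moreover,
\[
\|Pv\|^2=m_ym_a\int_X\left(f_2\cdot\rho_y\bar f_2\right)\cdot U_{\psi(a)}\left(\bar f_2\cdot\rho_yf_2\right)d\mu
=m_y\left\|\E{\bar f_2\cdot\rho_yf_2}{\mI(\psi(\Lambda))}\right\|_2^2 .
\]
The group $\psi(\Lambda)$ has finite index in $\Gamma$, so $\mI(\psi(\Lambda))$ has finitely many atoms $Y_i$. The last expression is thus $\sum_i\mu(Y_i)^{-1}m_y|\ip{\rho_yf_2}{\ind_{Y_i}f_2}|^2$, which is zero by (R2). Hence $W_m=0$. By symmetry, the same holds when $\E{f_1}{\mK_1}=0$. Since $\mK_1$ is invariant, the claim follows.

\medskip
Approximate $F$ and $G$ by finite sums of eigenfunctions of $\rho$ and $U\circ\varphi$, respectively. The eigenvalues involved define a homomorphism $\alpha$ from $\Lambda$ onto a dense subgroup of a compact abelian group $Z$. If the approximations are good enough, there is a neighborhood $O$ of the identity in $Z$ such that
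\[
\|\rho_gF-F\|_2\le\eps\quad\text{and}\quad\|U_{\varphi(g)}G-G\|_2\le\eps\qquad\text{whenever }\alpha(g)\in O.
\]
Let $\kappa=\kappa_0\circ\alpha$, where $\kappa_0\ge0$ is continuous, is supported in $O$, and has integral $1$. Then $m(\kappa)=1$, and $\kappa$ is a uniform limit of linear combinations of characters of $\Lambda$. Theorem \ref{thm: structure}(2) for $\Lambda$, the choice of $k$, and the claim together give
\[
m(\kappa\,c_A)\ge m_g\left[\kappa(g)I_g(F,F,F)\right]-3\eps .
\]

Now $I_g(F,F,F)=\int U_{\varphi(g)}F\cdot F\cdot\rho_gF\,d\mu$. On the support of $\kappa$, we may replace $\rho_gF$ by $F$ with error at most $\eps$. By (R2), we may then replace $U_{\varphi(g)}F$ by $U_{\varphi(g)}G$ without changing the weighted mean. Replacing this by $G$ costs at most another $\eps$. Hence, by Jensen's inequality,
\[
m(\kappa\,c_A)\ge\int_XGF^2\,d\mu-5\eps\ge\int_XG^3\,d\mu-5\eps\ge\mu(A)^3-5\eps .
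\]
Since $\kappa$ is bounded and $m(\kappa)=1$, the set $\{g\in\Lambda:c_A(g)>\mu(A)^3-6\eps\}$ has positive mass for $m$. As $m$ was arbitrary, this set is syndetic in $\Lambda$ by Lemma \ref{lem: means}(1), and therefore in $\Gamma$.
\end{proof}

\subsection{The nilpotent obstruction}

Bergelson, Host, and Kra \cite[Theorem 2.1]{bhk} used Behrend sets to show that Theorem \ref{thm: bhk} fails for the nonergodic map $(z,t)\mapsto(z,t+z)$. A nonabelian nilpotent quotient allows the same example to be placed inside an ergodic action.

\begin{prop} \label{prop: negative}
Suppose a finitely generated amenable group $\Gamma$ does not satisfy condition (iv) of Theorem \ref{thm: main}. Then there are an ergodic $\Gamma$-system and a subgroup $\Lambda_0$ of infinite index with the following property. For every $\ell\in\N$, there is a set $A$ such that
\[
\mu\left(A\cap T_g^{-1}A\cap T_{g^2}^{-1}A\right)<\mu(A)^\ell\qquad\text{for all } g\notin\Lambda_0 .
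\]
\end{prop}

\begin{proof}
Let $\Lambda$ be a finite index subgroup with a nilpotent quotient that is not virtually abelian. Dividing by the finite torsion subgroup, we obtain a nonabelian torsion-free nilpotent quotient. Let $\mathfrak q$ be its rational Mal'cev Lie algebra, and let $\log:\Lambda\to\mathfrak q$ be the resulting map, whose image spans $\mathfrak q$. Choose a linear functional $\lambda:\mathfrak q\to\Q$ that vanishes on $[\mathfrak q,[\mathfrak q,\mathfrak q]]$ but not on $[\mathfrak q,\mathfrak q]$. Set
\[
\zeta(g)=\sqrt2\,\lambda(\log g),\qquad\omega(g,h)=\tfrac{\sqrt2}{2}\,\lambda([\log g,\log h]).
\]
By the Baker--Campbell--Hausdorff formula,
\begin{equation} \label{eq: bch}
\zeta(gh)=\zeta(g)+\zeta(h)+\omega(g,h),
\end{equation}
and $\omega$ is a homomorphism in each variable. It is alternating and not identically zero, and all its nonzero values are irrational. The subgroup $\Lambda_0=\{g\in\Lambda:\omega(g,\cdot)=0\}$ has infinite index.

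Let $Z$ be the closure of $\{\omega(\cdot,h)\bmod1:h\in\Lambda\}$ in the compact group $\Hom(\Lambda,\T)$, where $\T=\mathbb{R}/\Z$. Equip $Y=Z\times\T$ with Haar measure, and define
\[
T_g(z,t)=\left(z+\omega(\cdot,g),\ t+z(g)+\zeta(g)\right).
\]
By \eqref{eq: bch}, this is an action of $\Lambda$. A commutator $g^{-1}h^{-1}gh$ acts by $(z,t)\mapsto(z,t+2\omega(g,h))$, which is an irrational rotation of the fibers for suitable $g,h$. So invariant functions depend only on $z$. They are constant because the rotations of $Z$ are dense. Thus the action is ergodic.

Since $\omega(g,g)=0$, the second coordinates of $(z,t)$, $T_g(z,t)$, and $T_{g^2}(z,t)$ are $t$, $t+s$, and $t+2s$, with $s=z(g)+\zeta(g)$. If $g\notin\Lambda_0$, the continuous homomorphism $z\mapsto z(g)$ takes an irrational value, so it maps $Z$ onto $\T$. Then $s$ is uniformly distributed and independent of $t$. For $A=Z\times B$ and $g\in\Lambda\setminus\Lambda_0$, the triple intersection in $Y$ therefore has measure
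\[
p(B)=\int_\T\int_\T\ind_B(t)\ind_B(t+s)\ind_B(t+2s)\,ds\,dt .
\]

By Behrend's theorem \cite{behrend}, there are sets $E\subseteq\{0,\dots,n-1\}$ of size $n^{1-o(1)}$ with no nontrivial three-term progression. Take
\[
B=\bigcup_{j\in E}\left[\frac{j}{2n},\frac{j}{2n}+\frac{1}{4n}\right).
\]
Every three-term progression in $B$ lies in just one of these intervals. Hence $p(B)\le1/n$, while $B$ has measure $n^{-o(1)}$.

Finally, let $X=\Gamma\times_\Lambda Y$ be the induced $\Gamma$-system. It is ergodic and consists of $[\Gamma:\Lambda]$ copies of $Y$. Place $A$ in the copy indexed by the trivial coset. For $g\notin\Lambda$, the sets $A$ and $T_g^{-1}A$ are disjoint. For $g\in\Lambda\setminus\Lambda_0$, the triple intersection has measure at most $1/n$. Since $\mu(A)=n^{-o(1)}$, any sufficiently large $n$ will do.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Clearly (i) implies (ii), and (ii) implies (iii) with $\ell=4$. A subgroup of infinite index has mass zero for every invariant mean, so it is not syndetic. Hence Proposition \ref{prop: negative} shows that (iii) implies (iv). Proposition \ref{prop: positive} shows that (iv) implies (i).
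\end{proof}

\end{document}
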